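\documentclass{amsproc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\tM}{\widetilde M}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{On local isometries of closed Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the passage from local to global isometries for an arbitrary closed real-analytic Lorentzian manifold. No homogeneity, geodesic completeness or field equation is assumed. We prove that every local Killing field extends to a complete Killing field on the universal cover. We then show that the analytic continuation of a local isometry into such a manifold can break down only at a Killing horizon. In the absence of Killing horizons the universal cover is therefore analytically inextendible and is determined by any of its open subsets. Applications to the geodesic completeness of connections with skew torsion are given.

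\medskip
{\bf Keywords}: Lorentzian manifold; Killing field; completeness; analytic continuation; Killing horizon; skew-symmetric torsion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed analytic Riemannian manifold determines its universal cover in a very strong way: every germ of isometry between two such covers extends to a global isometry, and every local Killing field generates a one-parameter group of isometries of the cover \cite{My,Nom,KN}. These facts turn local classifications into global ones. They rest on geodesic completeness, which closed Lorentzian manifolds need not have.

In Lorentzian geometry completeness is therefore often imposed as a hypothesis. Ernst and Galaev \cite{EG} determined the holonomy, torsion and curvature of Lorentzian connections with parallel skew torsion. Their global results concern naturally reductive spaces and go through the Ambrose--Singer theorem for complete manifolds. Melnick's structure theory of closed analytic Lorentzian manifolds with local symmetry \cite{Mel} assumes completeness as well. The hypothesis is known to be superfluous for several special geometries. Closed manifolds are geodesically complete if they have constant curvature \cite{Car,Kli}, are locally symmetric \cite{LS,AH}, or carry a timelike Killing field \cite{RS} or a parallel isotropic field \cite{MZ}. Warped products with a Lorentzian fibre of constant curvature and dimension at least three are treated in \cite{Z2,Fra}, and locally homogeneous 3-manifolds in \cite{DZ}. On the other hand, the universal cover of a Lorentzian torus with a Killing field may be extendible \cite{BM}.

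Here $M$ is any closed analytic Lorentzian manifold, of any dimension, and $\tM$ is its universal cover. There are two main results. Theorem \ref{Th1} says that \emph{every local Killing field of $M$ extends to a complete Killing field of $\tM$}. Theorem \ref{Th2} says that \emph{the continuation of a germ of isometry from any analytic Lorentzian manifold into $M$ can fail only at a Killing horizon to which all local Killing fields are tangent}. The Clifton--Pohl torus shows that this obstruction does occur. Theorem \ref{Th2} resembles the theorem of Moncrief and Isenberg on compact vacuum Cauchy horizons \cite{MI}, but it uses no field equation.

In Section \ref{SecWall} we show that the continuation of an isometry stops along a totally geodesic degenerate hypersurface, which we call a wall. This is a curved form of Carri\`ere's discompacity argument \cite{Car}, proved by a differential inequality instead of convexity. In Section \ref{SecTraj} we show that $M$ cannot be deformed into its walls along Killing trajectories. This volume argument is inspired by that of Goldman and Hirsch for affine manifolds \cite{GH}. The normal line of a wall is aligned with the curvature and all its derivatives in the sense of \cite{MCPP}. In Sections \ref{SecHom}, \ref{SecTwo}, \ref{SecOne} we exclude Killing fields transversal to a wall, according to the number of aligned lines. This gives Theorem~\ref{Th1} in Section \ref{SecSum}. Theorem \ref{Th2} is proved in Section \ref{SecHor}, and Section \ref{SecTor} returns to connections with skew torsion. Analyticity is used throughout, and we make no claim about general smooth metrics.

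\section{Preliminaries}\label{SecPrel}

Manifolds and metrics are real-analytic. Lorentzian manifolds are connected and have dimension $n+2\geq2$, and $\nabla$, $R$ denote the Levi-Civita connection and its curvature. We use Witt bases $p,e_1,\dots,e_n,q$, where $g(p,q)=1$, and put $(X\wedge Y)Z=g(X,Z)Y-g(Y,Z)X$. The endomorphism $q\wedge p$ is called a \emph{boost}; it has eigenvalue $1$ on $p$ and $-1$ on $q$. A unit timelike vector $a$ defines the Euclidean norm
$$|v|_a^2=g(v,v)+2g(v,a)^2$$
and a corresponding norm on tensors.

Let $M=\Gamma\backslash\tM$ be closed, and let $\g$ be the Lie algebra of Killing fields of $\tM$. Passing to a finite cover, we assume that $M$ is oriented and has an analytic unit timelike field $\zeta$. We write $|\cdot|=|\cdot|_\zeta$. The tensors $\nabla\zeta$ and $\nabla^kR$ are bounded on $\tM$.

For a Lorentzian manifold $N$, let $F(N)$ be its bundle of Witt bases, and let $K$ be the collection of all components of all $\nabla^kR$, viewed as functions on $F(N)$. The following facts are standard; see \cite[Ch.~VI]{KN} and \cite{Nom,Am,Gro}.
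\begin{itemize}
\item[(F1)] If $N$ is simply connected, every germ of a Killing field extends to $N$. Hence a germ of isometry $f$ between simply connected manifolds induces an isomorphism $f_*$ of their Killing algebras. A Killing field is a Jacobi field along each geodesic.
\item[(F2)] If a linear isometry $A$ between tangent spaces preserves all $\nabla^kR$, then $\exp\circ A\circ\exp^{-1}$ is a local isometry on every normal neighbourhood where it is defined.
\item[(F3)] The common kernel of the differentials of the functions $K$ is the tangent space to the orbit of the local Killing fields. So the level sets of $K$ are closed submanifolds of $F(N)$ whose components are orbits, and each frame has a neighbourhood in which the level sets are connected.
\end{itemize}
Two points are \emph{locally isometric} if a germ of isometry maps one to the other.

An isotropic line $\Real p\subset T_xN$ is \emph{aligned} if every $\nabla^kR$, written as a covariant tensor, vanishes on all tuples from a Witt basis $p,e_i,q$ in which $p$ occurs more often than $q$. This does not depend on the choice of $e_i,q$, and it is an analytic condition on the line.

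\begin{lem}\label{LemAl}
Let $x\in N$.
\begin{itemize}
\item[(a)] Let $a_i$ be unit timelike vectors at points $x_i\to x$, with $\Real a_i$ tending to an isotropic line $\ell$. If $|\nabla^kR|_{a_i}$ is bounded for each $k$, then $\ell$ is aligned.
\item[(b)] If there are at least two aligned lines at $x$, they span a Lorentzian subspace $L_x$, the isotropy algebra at $x$ contains $\so(L_x)$, and all isotropic lines of $L_x$ are aligned.
\item[(c)] Let $\Real p$ be the only aligned line at $x$. Then $g(a,p)$ is bounded on every set of unit timelike vectors $a\in T_xN$ on which each $|\nabla^kR|_a$ is bounded.
\end{itemize}
\end{lem}

\begin{proof}
(a) Along a subsequence there are convergent Witt bases in which $a_i=\pm(\mu_ip_i-\mu_i^{-1}q_i)/\sqrt2$ with $\mu_i\to\infty$. Replacing $p_i,q_i$ by $\mu_ip_i,\mu_i^{-1}q_i$ gives bases orthonormal for $|\cdot|_{a_i}$. So the components with more $p$'s than $q$'s tend to zero.

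(b) Two distinct lines $\Real p,\Real q$ are both aligned exactly when $q\wedge p$ annihilates all $\nabla^kR$. These bivectors span $\wedge^2L_x$. Now apply (F2).

(c) Suppose that $h_i=|g(a_i,p)|\to\infty$. There is $u_i$ in the unipotent group $\exp(p\wedge\Real^n)$ such that $a_i\in\langle p,u_iq\rangle$. The basis $p/(\sqrt2h_i)$, $u_ie_j$, $\sqrt2h_iu_iq$ is orthonormal for $|\cdot|_{a_i}$. Let $S=(R,\dots,\nabla^rR)$. The components of $u_i^{-1}S$ with more $q$'s than $p$'s tend to zero. The other components do not depend on $i$, since $\Real p$ is aligned. Orbits of connected unipotent groups are closed \cite[Theorem 3.1.4]{CG}, so the limit is $u^{-1}S$ for some $u$. Thus $\Real uq$ satisfies the alignment condition for $S$. As $r$ grows, the sets of such $u$ form a decreasing chain of non-empty algebraic sets. The chain stabilizes, and we obtain a second aligned line.
\end{proof}

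The normal line of a totally geodesic degenerate hypersurface $\Sigma$ is tangent to $\Sigma$ and parallel along it. We call $\Sigma$ a \emph{Killing horizon} if some non-zero local Killing field is everywhere normal to it. Zeros of this field are allowed; it cannot vanish on a hypersurface.

\begin{lem}\label{LemJac}
Let $\Sigma$ be such a hypersurface, $T_x\Sigma=p^\perp$, and let $Y$ be a Killing field. If $Y(x)\in p^\perp$ and $\nabla Y(x)$ preserves $p^\perp$, then $Y$ is tangent to $\Sigma$. If $Y(x)\in\Real p$ and $\nabla Y(x)\in p\wedge T_xN$, then $Y$ is normal to $\Sigma$.
\end{lem}

\begin{proof}
Along a geodesic $c$ of $\Sigma$ the operator $R(\cdot,\dot c)\dot c$ preserves $T\Sigma$. Being symmetric, it also preserves $T\Sigma^\perp$. Both subbundles are parallel, so the claims follow from the Jacobi equation.
\end{proof}

Finally, \emph{definable} means globally subanalytic. We use the following facts from \cite{DM}. A definable function of one variable is monotone and has a Puiseux expansion near $0^+$. Definable families of non-empty sets admit definable sections. A definable family over $(0,1]$ is definably trivial over some $(0,t_1]$. Also, the ring of germs of analytic functions along a compact cube is Noetherian \cite{Fri}. Hence any system of equations that is analytic in variables ranging over a compact manifold, and polynomial in the remaining variables, defines a definable set.

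\section{Continuation of isometries}\label{SecWall}

Let $\dim N=\dim M$. A \emph{wall} at $x\in N$ is a triple $(U,\Sigma,f)$ such that:
\begin{itemize}
\item $U$ is a simply connected neighbourhood of $x$, divided into two domains by a connected hypersurface $\Sigma\ni x$;
\item $\Sigma$ is totally geodesic and degenerate, and its normal lines are aligned;
\item $f$ is a local isometry from one of the domains, $U^+$, to $\tM$, and $\|df\|\to\infty$ at every point of $\Sigma$.
\end{itemize}
We shrink $U$ whenever necessary.

\begin{prop}\label{PropWall}
Let $c:[0,1]\to N$ be a path. Suppose that a germ of isometry from $N$ to $\tM$ can be continued along $c|_{[0,1)}$, but not along $c$. Then there is a wall $(U,\Sigma,f)$ at $c(1)$ such that, for $t<1$ close to $1$, the point $c(t)$ lies in $U^+$ and the continued germ is that of $f$.
\end{prop}

\begin{proof}
Choose a unit timelike field $\zeta_0$ near $c(1)$, and denote its norm also by $|\cdot|$. We work over a relatively compact coordinate box centred at $c(1)$. Constants $C$ depend only on this box and on $M$. For a germ of isometry $f$ put
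$$a=df^{-1}\zeta,\qquad \lambda=-g(a,\zeta_0),\qquad \nu=a/\lambda .$$
We choose the sign of $\zeta_0$ so that $\lambda\geq1$. Then $g(\nu,\nu)=-\lambda^{-2}$, $|\nu|^2\leq2$, and
\begin{equation}\label{df}
|df(v)|^2=g(v,v)+2\lambda^2g(\nu,v)^2 .
\end{equation}
So $\lambda$ is comparable to $\|df\|$. By (F2) and the compactness of $M$, the germ extends to a ball of radius $1/(C\lambda)$. Consequently $\lambda\to\infty$ along any path at whose end the continuation fails.

Let $w=\nabla_va$ and $w_0=-g(w,\zeta_0)$. Then $w\perp a$ and $w-w_0\nu\perp\zeta_0$, whence
$$|w-w_0\nu|^2+(w_0/\lambda)^2=g(w,w)=g(\nabla_{df(v)}\zeta,\nabla_{df(v)}\zeta)\leq C|df(v)|^2 .$$
Differentiation gives $v(\log\lambda)=w_0/\lambda-g(\nu,\nabla_v\zeta_0)$ and $\nabla_v\nu=(w-w_0\nu)/\lambda+g(\nu,\nabla_v\zeta_0)\nu$. Therefore
\begin{equation}\label{est}
|v(\log\lambda)|\leq C(|v|+|df(v)|),\qquad
|\nabla_v\nu-g(\nu,\nabla_v\zeta_0)\nu|\leq C|df(v)|/\lambda .
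\end{equation}
By \eqref{df} and \eqref{est}, we have $|\nabla\nu|\leq C$ for all germs, and $|v(\log\lambda)|\leq C|v|$ if $v\perp\nu$.

Take coordinates $(y,t)\in\Real^{n+1}\times\Real$ with $\partial_t=\zeta_0$. On the manifold of germs over the box consider the fields
$$W_\eta=\sum_i\eta_i\big(\partial_{y_i}+g(\nu,\partial_{y_i})\partial_t\big),\qquad\eta\in\Real^{n+1}.$$
Their coefficients are bounded together with their first derivatives. Since $W_\eta\perp\nu$, the derivative of $\log\lambda$ along $W_\eta$ is bounded. So a trajectory of $W_\eta$ exists as long as its projection stays in the box.

Choose small $0<r\ll r'$ such that, for $|\eta|<2r$, trajectories starting over $\{|y|<r,|t|<r'\}$ exist up to time $1$ and change $t$ by less than $r'/2$. We may assume that $c$ lies in $B=\{|y|<r,|t|<r'/2\}$. Let $c(0)=(y_0,s_0)$, and let $J\subset(-r',r')$ be the maximal interval around $s_0$ such that the germ continues along $\{y_0\}\times J$. Apply to these germs the time-one flows of $W_{y-y_0}$, $|y|<r$. We obtain germs over points $(y,h(y,s))$, $s\in J$. By the variational equation, $\partial_sh>0$ and the functions $h(\cdot,s)$ are uniformly Lipschitz. The germs thus form a single local isometry $f$ on a domain
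$$D=\{|y|<r,\ h_-(y)<t<h_+(y)\}$$
with Lipschitz functions $h_\pm$.

If $\sup J=r'$, the graph of $h_+$ misses $B$. Otherwise $\lambda\to\infty$ as $s\to\sup J$, uniformly in $y$. The same holds for the lower end. So $\lambda\to\infty$ at each point of $\partial D\cap B$. It follows that $c([0,1))\subset D$ and $c(1)\in\partial D$. Say $c(1)$ lies on the graph $\Sigma$ of $h_+$.

Near $c(1)$ the field $\nu$ is Lipschitz on $D$. It extends to $\Sigma$, where it is isotropic and, by Lemma \ref{LemAl}(a), aligned. Trajectories of $W_\eta$ whose initial points tend to $\Sigma$ converge to curves in $\Sigma$, because $\lambda\to\infty$ on them. These curves are tangent to $W_\eta$, and by \eqref{est} we have $\nabla_v\nu=g(\nu,\nabla_v\zeta_0)\nu$ along them. Thus the partial derivatives of $h_+$ and $\nu|_\Sigma$ are smooth functions of $(y,h_+,\nu)$. Hence $\Sigma$ is smooth, and $T\Sigma=\nu^\perp$ is parallel along $\Sigma$. So $\Sigma$ is totally geodesic, and in particular analytic.
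\end{proof}

\section{On incomplete trajectories}\label{SecTraj}

Let $\varphi^Y_t$ be the local flow of $Y\in\g$, and let $\tau(x,Y)\in(0,\infty]$ be the forward lifetime of the trajectory of $x$. The function $\tau$ is lower semicontinuous.

\begin{rem}\label{RemEsc}
Let $(U,\Sigma,f)$ be a wall. Suppose that a trajectory of a Killing field $Y$ of $U$ runs in $U^+$ and then reaches $\Sigma$. Its image is a trajectory of $f_*Y$ that ends at that moment. Otherwise the identity $f=\varphi_s^{f_*Y}\circ f\circ\varphi^Y_{-s}$ would bound $df$ along it.
\end{rem}

Conversely, let $\tau_0=\tau(x,Y)<\infty$. The map $\varphi^Y_{\tau_0}$ is defined near $\varphi^Y_{-s}(x)$ for small $s>0$. It cannot be continued to $x$, since $\varphi^Y_{\tau_0-s}(x)$ has no limit as $s\to0$. Proposition \ref{PropWall} gives a wall $(U,\Sigma,f)$ at $x$ such that
\begin{equation}\label{wall}
\varphi^Y_{-s}(x)\in U^+\quad\text{and}\quad f=\varphi^Y_{\tau_0}\ \text{ near }\varphi^Y_{-s}(x)\qquad\text{for small }s>0 .
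\end{equation}
In particular, $Y$ is not everywhere tangent to $\Sigma$. We call the pair $(x,Y)$ \emph{transversal} if $\tau(x,Y)<\infty$ and $Y(x)\notin T_x\Sigma$.

\begin{lem}\label{LemEsc}
Near a transversal pair $(x,Y)$ the function $\tau$ is finite and analytic, and $\Sigma=\{\tau(\cdot,Y)=\tau_0\}$ near $x$. There is an analytic map $\Psi$ from a neighbourhood of $(x,Y,\tau_0)$ to $U$ such that
$$\varphi^{Y'}_t(x')=f(\Psi(x',Y',t))\ \text{ for }t<\tau(x',Y'),\qquad\Psi(x',Y',\tau(x',Y'))\in\Sigma .$$
\end{lem}

\begin{proof}
Fix a small $s>0$. Let $y'$ be the point near $\varphi^Y_{-s}(x)$ with $f(y')=\varphi^{Y'}_{\tau_0-s}(x')$. Let $\Psi(x',Y',t)$ be the image of $y'$ under the flow of $f_*^{-1}Y'$ for time $t-\tau_0+s$. For $Y'=Y$ this is $\varphi^Y_{t-\tau_0}(x')$. By the implicit function theorem, the time at which $\Psi$ reaches $\Sigma$ is analytic in $(x',Y')$. By Remark \ref{RemEsc} it equals $\tau(x',Y')$.
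\end{proof}

\begin{lem}\label{LemDeg}
There is no smooth map $x\mapsto Y_x$ from $\tM$ to $\g$ such that $Y_{\gamma x}=\gamma_*Y_x$ for all $\gamma\in\Gamma$ and all pairs $(x,Y_x)$ are transversal.
\end{lem}

\begin{proof}
Given such a map, put $F_s(x)=\varphi^{Y_x}_{s\tau(x,Y_x)}(x)$, $0\leq s<1$. This descends to a smooth homotopy of $M$ starting at the identity, so $\int_MF_s^*\vol=\int_M\vol>0$. By Lemma \ref{LemEsc}, locally $F_s=f\circ\Psi_s$ for $s$ near $1$, where $\Psi_s$ converges smoothly to a map into a hypersurface. Hence $F_s^*\vol=\pm\Psi_s^*\vol$ tends to zero locally uniformly. Since $M$ is compact, this is a contradiction.
\end{proof}

\section{Two aligned lines: $\g$ is transitive}\label{SecHom}

The following auxiliary case will be applied to orbits. For $\dim L\geq3$ it is close to \cite[Theorem 1.2]{Z2}. We give one proof for all $\dim L\geq2$.

\begin{prop}\label{PropHom}
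Suppose that $\g$ is transitive and that there are at least two aligned lines at each point. Then all fields from $\g$ are complete.
\end{prop}

\begin{proof}
Write $T\tM=L\oplus E$, where $L$ is given by Lemma \ref{LemAl}(b), $E=L^\perp$ and $\dim L=k+1$.

\emph{Step 1: a symmetric pair.} In normal coordinates $(w,z)\in L_x\oplus E_x$, the Taylor coefficients of the quadratic form $g$ are polynomials in $(w,\dot w)$ invariant under $\mathrm{SO}(L_x\otimes\mathbb C)$. A generic pair $(w,\dot w)$ is sent to $(-w,-\dot w)$ by a rotation in its plane. Hence $(w,z)\mapsto(-w,z)$ is a local isometry. It splits $\g$ into the $\pm1$-eigenspaces $\fk_x\oplus\fl_x$. The isotropy algebra preserves $L_x$, so it lies in $\fk_x$. Therefore evaluation at $x$ maps $\fk_x$ onto $E_x$ and identifies $\fl_x$ with $L_x$. Let $Y_v\in\fl_x$ correspond to $v\in L_x$. The map $v\mapsto Y_v$ commutes with local isometries, so it is analytic.

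Fix a base point and omit it from the notation. The $\so(L)$-module $\g$ is completely reducible, since it embeds in $T_x\tM\oplus\so(T_x\tM)$. All composition factors of $\fk/\so(L)$ are trivial. So $\fk$ normalizes $\so(L)$ and acts on $\fl=L$ by elements of $\so(L)\oplus\Real\,\mathrm{id}$. Next,
$$[[v_1,v_2],v_3]=-\kappa\big(g(v_2,v_3)v_1-g(v_1,v_3)v_2\big),\qquad v_i\in\fl,$$
for some $\kappa\in\Real$. For $k\geq2$ this follows from $\so(L)$-invariance and the Jacobi identity. For $k=1$ the element $[p,q]$ acts diagonally on $\fl=\langle p,q\rangle$, with zero trace because it commutes with itself. If $\kappa\neq0$, then $\fk$ acts by elements of $\so(L)$, since it preserves this tensor. If $k=1$, we change the sign of $g|_L$ if necessary to get $\kappa\leq0$, and ``timelike'' refers to the new sign.

\emph{Step 2: a map to a space form.} The formulas
$$A(w,t)=([A,w],0),\qquad v(w,t)=(tv,-\kappa g(v,w)),\qquad A\in\fk,\ v\in\fl,$$
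define a representation of $\g$ on $L\oplus\Real$. Let $X$ be the Minkowski space $\{t=1\}$ if $\kappa=0$, and the quadric $\{\kappa g(w,w)+t^2=1\}$ of curvature $\kappa$ otherwise. Then $\g$ acts on $X$ by complete homothetic fields, which are Killing if $\kappa\neq0$. The subalgebra $\fk$ fixes $o=(0,1)$, and $\fl$ acts by the transvections at $o$.

Consider the orbit in $\tM\times X$ through the base point and $o$. It has the dimension of $\tM$, and it covers $\tM$ because the fields on $X$ are complete. So it is the graph of an equivariant map $\delta:\tM\to X$. By equivariance, $\ker d\delta=E$ and $d\delta|_L$ is conformal, and even isometric if $\kappa\ne0$. Moreover, $\delta$ maps the trajectory of $Y_v$ with initial velocity $v$ to a geodesic $c_v$ of $X$.

Call a function $u$ on $X$ \emph{null} if it is an affine function (for $\kappa=0$), or the restriction of a linear function (for $\kappa\neq0$), with non-zero isotropic gradient in the ambient flat space. Then $du$ has no zeros and
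\begin{equation}\label{hess}
\nabla du=-\kappa u\,g,\qquad g(du,du)=-\kappa u^2 .
\end{equation}
For each isotropic $p\in TX$, the hypersurface $\exp(p^\perp)$ is locally the zero set of a null function.

\emph{Step 3: lifetimes.} For $v\in L_x$ put $\tau(v)=\tau(x,Y_v)$. Suppose that $\tau(v)<\infty$. Let $(U,\Sigma,f)$ be the wall \eqref{wall}, and let $p\in L_x$ be its normal. Near $x$, the hypersurface $\Sigma=\exp(p^\perp)$ consists of the points that stay near $x$ under the backward flow of a boost $q\wedge p\in\so(L_x)$. The same description applies in $X$, so $\delta(\Sigma)\subset\exp(d\delta(p)^\perp)$. Also $\delta\circ f=h\circ\delta$ for a homothety $h$ of $X$. Hence $\Sigma=\{u\circ h\circ\delta=0\}$ for a null function $u$. The function $u\circ c_v$ vanishes at $\tau(v)$, but not just before. By \eqref{hess} this zero is simple, so $(x,Y_v)$ is transversal. By Lemma \ref{LemEsc}, $\tau$ is analytic near $v$ and
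\begin{equation}\label{zero}
u(c_{v'}(\tau(v')))=0\qquad\text{for $v'$ near $v$}.
\end{equation}

Now assume that some field from $\g$ is incomplete, so that a wall exists. Consider the timelike vectors of $L$ if $\kappa\leq0$, and the non-zero isotropic vectors of $L$ if $\kappa>0$. One of them is transversal to the wall. By Remark \ref{RemEsc}, $\tau$ is finite somewhere on one of the two components $\C$ of this set of vectors. Passing to a double cover of $M$, we assume that $\Gamma$ preserves $\C$. Fix $u$ as in \eqref{zero}.

If $\kappa\leq0$, put $\C'=\C$. If $\kappa>0$, put $\C'=\{v\in\C: du(d\delta(v))\neq0\}$. By \eqref{hess}, the removed vectors are those with $u\circ\delta=0$ and $d\delta(v)$ proportional to $\operatorname{grad}u$. They form a submanifold of codimension $k\geq2$. So $\C'$ is connected and dense in $\C$. For $v\in\C'$ the function $u\circ c_v$ is a non-constant affine function or a non-zero sinusoid. Hence
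$$\mathcal Z=\{(v,t)\in\C'\times\Real: u(c_v(t))=0\}$$
is a covering of $\C'$. By analyticity, \eqref{zero} holds on a whole component of $\{v\in\C':\tau(v)<\infty\}$. The graph of $\tau$ over this component is open in $\mathcal Z$, and it is closed by semicontinuity. Thus $\tau$ is finite and satisfies \eqref{zero} on all of $\C'$.

\emph{Step 4: the contradiction.} If $\kappa\leq0$, the fibres of $\C$ are open convex cones, so $\C$ has a smooth $\Gamma$-invariant section $v(x)$. The map $x\mapsto Y_{v(x)}$ contradicts Lemma \ref{LemDeg}.

If $\kappa>0$, then $u\circ\delta=-\tau(v)\,du(d\delta(v))$ for $v\in\C'$, so $u\circ\delta$ has no zeros. The form $d\log|u\circ\delta|$ vanishes on $E$ and equals $-1/\tau$ on $\C$. Hence it descends to $M$. The mean curvature of the fibres of $\delta$ is $\so(L)$-invariant, so it is zero. The divergence of our form is therefore the Laplacian of $\log|u|$ on $X$, which is $-k\kappa\neq0$ by \eqref{hess}. This is impossible on a closed manifold.
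\end{proof}

\section{Two aligned lines: the general case}\label{SecTwo}

Let $\I$ be the set of points $x\in\tM$ at which there is a wall and a field $Y\in\g$ with $Y(x)\notin T_x\Sigma$. This set is invariant under local isometries. Moving $\Sigma$ by the flow of $Y$ shows that it is open. By Remark \ref{RemEsc}, each point of $\I$ is locally isometric to a point of an incomplete trajectory. We write $\g(x)=\{Y(x):Y\in\g\}$.

\begin{lem}\label{LemOrb}
If $x\in\I$ has at least two aligned lines, then $\g(x)$ is not a Lorentzian subspace.
\end{lem}

\begin{proof}
Let $P\subset F(M)$ be the level set of $K$ containing a frame at the image of $x$, and let $H\subset\mathrm O(1,n+1)$ be its stabilizer. By (F3), $O=P/H$ is a manifold injectively immersed in $M$, on which the local Killing fields are transitive. It consists of the points locally isometric to $x$.

We claim that $O$ is compact. Let $f$ be a germ of isometry at $x$ with values in $M$, and put $a=df^{-1}\zeta$. The norms $|\nabla^kR|_a$ are bounded independently of $f$. Fix a timelike vector $e_-\in L_x$. Composing $f$ with an element of $\mathrm{SO}^0(L_x)$, we achieve $a\in\Real e_-\oplus L_x^\perp$. This subspace contains no aligned line, so these vectors $a$ are bounded by Lemma \ref{LemAl}(a). Thus $O$ is the image of a compact subset of $P$.

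Suppose that $\g(x)$ is Lorentzian. Being $\so(L_x)$-invariant, it contains $L_x$. So each component of $O$ is a closed Lorentzian manifold with a boost in its isotropy algebra, and hence with two aligned lines. By Proposition \ref{PropHom}, all trajectories of $\g$ over $O$ are complete. This contradicts $x\in\I$.
\end{proof}

\begin{prop}\label{PropTwo}
Each point of $\I$ has exactly one aligned line.
\end{prop}

\begin{proof}
Let $x\in\I$. Take a wall at $x$ with normal $p$, and a field $Y\in\g$ transversal to all of $\Sigma$, so that $\Sigma\subset\I$. Suppose that $\Real q$ is a second aligned line. Let $B\in\g$ satisfy $B(x)=0$ and $\nabla B(x)=q\wedge p$. In the normal coordinates $\exp(vp+z+uq)$ we have
$$\Sigma=\{u=0\},\qquad B=v\partial_v-u\partial_u .$$
By Lemma \ref{LemJac}, $B$ is normal to $\Sigma$. So the $v$-lines in $\Sigma$ are isotropic geodesics up to parametrization. Along each of them $B$ is a tangent Jacobi field that vanishes at $v=0$ with derivative $1$. Hence $\nabla_BB=B$ on $\Sigma$.

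If $y\in\Sigma$ and $\partial_v\in\g(y)$, then $\g(y)$ is Lorentzian, because $g(Y,\partial_v)\neq0$. At the points of $\Sigma$ with $v=0$ the field $B$ vanishes and $\nabla B$ is a boost, so there are two aligned lines. Lemma \ref{LemOrb} now gives two conclusions:
\begin{itemize}
\item at the points of $\Sigma$ with $v=0$ we have $\partial_v\notin\g(y)$;
\item at the points of $\Sigma^+=\Sigma\cap\{v>0\}$ the only aligned line is $\Real B$.
\end{itemize}

Let $\V\subset\tM$ be the set of points locally isometric to points of $\Sigma^+$. Define a field $V$ on $\V$ by transporting the vectors $B(y)$, $y\in\Sigma^+$, by local isometries. To see that this is consistent, let a germ $\phi$ map $y'\in\Sigma^+$ to $y\in\Sigma^+$, and put $W=\phi_*B$. Then $W(y)=cB(y)$ with $c\neq0$, and $\nabla_{B(y)}W=B(y)$. Along the $v$-line through $y$, the Jacobi field $W-B$ has initial value $(c-1)B(y)$ and zero initial derivative. So it is parallel and tangent to the line. Evaluating it at $v=0$ gives $c=1$.

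Using the flow of $Y$ we see that $\V$ is open and $V$ is smooth. Both are $\Gamma$-invariant. At $y\in\Sigma^+$ take a Witt basis $V,e_i,q'$. Since $V$ is isotropic and spans a line parallel along $\Sigma$,
$$\operatorname{div}V=g(\nabla_VV,q')+g(\nabla_{q'}V,V)+\sum_ig(\nabla_{e_i}V,e_i)=1 .$$
By invariance, $\operatorname{div}V=1$ on all of $\V$.

The trajectory of $V$ through $y\in\V$ is that of a Killing field $W=\phi_*B$, because the flow of $W$ preserves $\V$, $V$ and $W$. Near $y$ it runs along the geodesic tangent to the only aligned line. If $\tau(y,W)$ were finite, the hypersurface of the corresponding wall would contain this geodesic, contrary to \eqref{wall}. So the flow of $V$ is defined for all $t>0$. It maps $\Gamma\backslash\V$ injectively into itself and multiplies volume by $e^t$. This is impossible, since the volume of $\Gamma\backslash\V$ is finite and positive.
\end{proof}

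\section{One aligned line}\label{SecOne}

Let $\ell$ be the field of aligned lines on $\I$. The hyperplanes $\ell^\perp$ are tangent to an analytic foliation of $\I$ by hypersurfaces of walls. This foliation is invariant under local isometries.

\begin{lem}\label{LemTr}
Every pair $(x,Y)$ with $\tau(x,Y)<\infty$ is transversal.
\end{lem}

\begin{proof}
Let $\Sigma=\{\rho=0\}$ be the hypersurface from \eqref{wall}, where $d\rho\neq0$, and suppose that $Y(x)\in T_x\Sigma$. For $y\in\Sigma$ write $\rho(\varphi^Y_t(y))=t\,j_t(y)$, so that $j_0=Y\rho$. As $Y$ is not everywhere tangent to $\Sigma$, Lemma \ref{LemJac} gives $dj_0(x)\neq0$. So for small $t$ the sets $C_t=\{j_t=0\}$ are, near $x$, hypersurfaces of $\Sigma$ that are graphs over one domain.

For $t\neq0$ the hypersurfaces $\Sigma$ and $\varphi^Y_{-t}(\Sigma)$ cross transversally along $C_t$. The points of $C_t$ thus have two aligned lines and do not belong to $\I$. Hence $C_t\subset C_0$, and so $C_t=C_0\ni x$. Then the degenerate hyperplanes $T_x\varphi^Y_{-t}(\Sigma)$ contain $T_xC_0$, differ from $T_x\Sigma$, and tend to $T_x\Sigma$. But a subspace of codimension two lies in at most two degenerate hyperplanes.
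\end{proof}

By Lemmas \ref{LemEsc} and \ref{LemTr}, for each $Y\in\g$ the function $u=\tau(\cdot,Y)$ is finite on an open subset of $\I$. It is analytic there, and
\begin{equation}\label{u}
Yu=-1,\qquad\ker du=\ell^\perp,\qquad u\to\infty\ \text{ at the boundary of this subset}.
\end{equation}

\begin{prop}\label{PropOne}
The set $\I$ is empty.
\end{prop}

\begin{proof}
\emph{Step 1: the choice of a field.} Suppose that $x\in\I$, and let $(U,\Sigma,f)$ be a wall at $x$. The algebra $\g$ acts transitively on the local leaf space of $\ell^\perp$. By Lie's classification of transitive algebras on a line, its image is the algebra of translations, the affine algebra, or $\mathfrak{sl}(2,\Real)$. We call the first two possibilities the \emph{affine case} and the third the \emph{projective case}. Choose a field that points out of $U^+$ and induces a translation, respectively a rotation. Let $Y$ be its image under $f_*$.

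Put $u=\tau(\cdot,Y)$. By Remark \ref{RemEsc}, near $x$ the function $u\circ f$ is the time needed to reach $\Sigma$. Let $\U$ be the corresponding component of $\{u<\infty\}$. After rescaling $Y$, each $W\in\g$ satisfies
$$Wu=w(u),$$
where $w\in\langle1,u\rangle$ in the affine case, and $w$ runs through $\langle1,\cos u,\sin u\rangle$ in the projective case. By analyticity this holds on all of $\U$. Changing the sign of $\zeta$, we assume that $u$ decreases along future timelike curves. By \eqref{u}, such curves cannot leave $\U$.

\emph{Step 2: translates.} Let $\gamma\in\Gamma$, $y\in\U\cap\gamma\U$ and $u'=u\circ\gamma^{-1}$. In the algebra induced on the local leaf space at $y$, translations and rotations are characterized algebraically, as the non-zero elements of the nilradical and the elliptic elements respectively. So $\gamma_*Y$ induces one of them, and its function $w$ has no zeros on $\Real$. Since $du'$ is a positive multiple of $du$, we have $w<0$.

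In the affine case it follows that $u'=cu+d$, $c>0$, on the component of $y$ in $\U\cap\gamma\U$. By \eqref{u} this component is closed in both $\U$ and $\gamma\U$. Hence $\gamma\U=\U$. As $\inf u=\inf u'=0$, we get $d=0$. So $\gamma$ preserves $du/u$.

\emph{Step 3: discs.} Fix a small $\varepsilon>0$, depending only on $M$. For $y\in\U$ let $S_y$ be the image under $\exp$ of the $\varepsilon$-ball in $\ell_y^\perp$. By analyticity, $S_y$ is totally geodesic and degenerate, with aligned normals. So $u$ is constant on the component of $y$ in $S_y\cap\U$. By \eqref{u} this component is all of $S_y$.

Along a geodesic $c$ of $S_y$ through $y$, let $p$ be a parallel normal. The form $g(R(\cdot,\dot c)\dot c,p)$ vanishes on $p^\perp$. Hence $J=g(Y,p)$ solves an equation $\ddot J=\beta J$ with uniformly bounded $\beta$. Since $J$ has no zeros on $(-\varepsilon,\varepsilon)$, the Riccati equation bounds $\dot J/J$ on $[-\varepsilon/2,\varepsilon/2]$. As $du=-g(p,\cdot)/J$, the norm $|du|$ varies by a uniformly bounded factor on the disc of half the radius.

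\emph{Step 4: boundary points.} For $z\in\tM$ put $\sigma_z(s)=\exp(s\zeta_z)$. If $y\in\U$ is close to $z$, then $S_y$ meets $\sigma_z$ close to $z$, because degenerate hyperplanes are uniformly transversal to $\zeta$.

Let $z\in\partial\U$. It follows that, for small $|s|$, the point $\sigma_z(s)$ lies in $\U$ exactly when $s>0$. For $s>0$ let $\xi(s)$ be the aligned vector at $\sigma_z(s)$ with $g(\xi,\zeta)=-1$. Alignment is an analytic condition and $\xi(s)$ is unique, so $\xi$ is definable. Hence so are the functions
$$j(s)=|g(Y,\xi(s))|,\qquad w(u(\sigma_z(s)))=-g(W,\xi(s))/g(Y,\xi(s)).$$
Since $u(\sigma_z(s))\to\infty$ as $s\to0$, the function $\sin u(\sigma_z(s))$ is not definable. So we are in the affine case.

Along $\sigma_z$ we have $|du|=\sqrt2/j$. The function $j$ is monotone on some $(0,s_0]$. It must tend to $0$ as $s\to0$, since $u$ is unbounded. Therefore
$$u(\sigma_z(s))\leq C+C\int_s^{s_0}\frac{ds'}{j(s')}\leq\frac{C'}{j(s)} .$$
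Thus $|du|/u$ has a positive lower bound on $\sigma_z((0,s_0])$. By Step 3, it has one on the intersection of $\U$ with a neighbourhood of $z$.

\emph{Step 5: $\U=\tM$.} Suppose that $\partial\U\neq\emptyset$. Applying \eqref{u} to $-Y$, we see that $u+\tau(\cdot,-Y)$ is locally constant where it is finite, and that this set is open and closed in $\U$. As $u$ is unbounded, the set is empty. So for $y\in\U$ the points $y_t=\varphi^Y_{-t}(y)$ are defined for all $t>0$, and $u(y_t)=u(y)+t$. The flow preserves $\operatorname{grad}u\in\ell$. By Lemma \ref{LemAl}(c), applied to the pull-backs of $\zeta(y_t)$ to $y$, the norm $|du|(y_t)$ is bounded. Hence $(|du|/u)(y_t)\to0$.

Choose $t_i\to\infty$ and $\gamma_i\in\Gamma$ with $\gamma_iy_{t_i}\to z$. For a fixed small $s>0$ and all large $i$, the domain $\gamma_i\U$ contains $\sigma_z(s)$. By Step 2 these domains coincide, and we may assume that they equal $\U$. Then $z\in\overline\U$, and $|du|/u\to0$ along the sequence $\gamma_iy_{t_i}$. This is impossible for $z\in\U$, and by Step 4 also for $z\in\partial\U$.

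\emph{Step 6: the contradiction.} Take a smooth function $\chi\geq0$ with compact support on $\tM$ such that $\sum_\gamma\chi(\gamma^{-1}y)=1$, and put
$$Y_y=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}y)\,\gamma_*Y\in\g .$$
By Steps 2 and 5, the function $w$ of each $Y_y$ is negative on all of $\Real$. Since $u>0$ on $\tM$, we have $\tau(y,Y_y)<\infty$. By Lemma \ref{LemTr} all these pairs are transversal. This contradicts Lemma \ref{LemDeg}.
\end{proof}

\section{Summary}\label{SecSum}

The preceding sections give the first main result.

\begin{theorem}\label{Th1}
Let $M$ be a closed real-analytic Lorentzian manifold. Then every local Killing field of $M$ extends to a complete Killing field of $\tM$. Thus the algebra of germs of Killing fields at any point of $M$ is the Lie algebra of $\mathrm{Isom}(\tM)$.
\end{theorem}

\begin{proof}
The extension exists by (F1). If it were incomplete, \eqref{wall} would give a wall to which it is not everywhere tangent. Then $\I\neq\emptyset$, contrary to Proposition \ref{PropOne}.
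\end{proof}

\begin{ex}
The affine group of the line acts isometrically and simply transitively on the half-plane $u>0$ with the metric $2\,du\,dv$. An invariant field $\zeta$ satisfies all the bounds of Section \ref{SecPrel}, yet the Killing field $\partial_u$ is incomplete. So a cocompact isometry group cannot replace the closed quotient in Theorem \ref{Th1}.
\end{ex}

\section{Killing horizons}\label{SecHor}

\begin{theorem}\label{Th2}
Let $M$ be a closed real-analytic Lorentzian manifold, let $N$ be any real-analytic Lorentzian manifold of the same dimension, and let $c:[0,1]\to N$ be a path. Suppose that a germ of isometry from $N$ to $M$ can be continued along $c|_{[0,1)}$, but not along $c$. Then:
\begin{itemize}
\item $c(1)$ lies on a Killing horizon $\Sigma$, and near $c(1)$ the continuation is a local isometry defined on one side of $\Sigma$;
\item every germ of a Killing field at $c(1)$ is tangent to $\Sigma$;
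\item $M$ also contains a Killing horizon.
\end{itemize}
\end{theorem}

\begin{proof}
Lift the germ to $\tM$, and let $(U,\Sigma,f)$ be the wall from Proposition \ref{PropWall}. The second statement follows from Remark \ref{RemEsc} and Theorem \ref{Th1}.

Let $y(t)$, $0\leq t\leq1$, be a geodesic with $y(0)=c(1)$ and $y(t)\in U^+$ for $t>0$. Let $e(t)$ be a parallel frame along it. The sets
$$P_t=\{s\in F(M):K(s)=K(e(t))\},\qquad t>0,$$
form a definable family, and $P_t$ contains the projection of $df(e(t))$. The family is definably trivial for small $t$. So it has a continuous definable section $s(t)$ lying in the same component of $P_t$ as this projection.

We claim that $s(t)$ is unbounded as $t\to0$. Otherwise it has a limit $s_0$, and (F2) gives a local isometry $f_0$ near $y(0)$ with $df_0(e(0))=s_0$. By (F3), for small $t$ the frames $df_0(e(t))$ and $s(t)$ lie in one orbit. This orbit also contains the projection of $df(e(t))$. Lift $f_0$ to $\tM$. By Theorem \ref{Th1}, $f=\phi\circ f_0$ near $y(t)$ for a global isometry $\phi$ of $\tM$. Then $df$ is bounded along $y$, a contradiction.

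By the Cartan decomposition and definable choice we can write
$$s(t)=m(t)\,b(t)\,h(t)$$
with definable factors. Here $m(t)$ is a Witt basis orthonormal for $|\cdot|$, and $h(t)$ lies in the maximal compact subgroup of $\mathrm O(1,n+1)$. The element $b(t)$ maps $p\mapsto\mu^{-1}p$ and $q\mapsto\mu q$, fixes the $e_i$, and $\mu(t)\to\infty$. By the Puiseux expansions, $m$ and $h$ have limits $m_0$ and $h_0$, their derivatives are $o(1/t)$, and $t\dot\mu/\mu$ has a non-zero limit.

Let $\omega$ be the Cartan connection on the frame bundles, that is, the sum of the solder form and the Levi-Civita form. It takes values in $\so(1,n+1)\ltimes\Real^{1,n+1}$, and its value on the lift of a Killing field $Z$ is given by $Z$ and $\nabla Z$. The derivatives of $K$ along $\omega$-constant fields are universal linear expressions in $K$. Differentiating $K(s(t))=K(e(t))$ and using (F3), we find that $\omega(\dot s)-\omega(\dot e)$ is the value at $e(t)$ of a Killing field $Z_t$ of $U$. We have
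$$\omega(\dot s)=\Ad(h^{-1})\Big(\Ad(b^{-1})\,\omega(\dot m)+\frac{\dot\mu}{\mu}\,p\wedge q\Big)+h^{-1}\dot h .$$
The operator $\Ad(b^{-1})$ multiplies $\Real p\oplus(p\wedge\Real^n)$ by $\mu$, and its other eigenvalues are $1$ and $\mu^{-1}$. So the value of $Z_t$ has norm at least $\mathrm{const}/t$, and its distance from $\Ad(h^{-1})(\Real p\oplus(p\wedge\Real^{1,n+1}))$ is $o(1/t)$. Normalizing and passing to a limit, we obtain a Killing field $Z\neq0$ of $U$ such that, at $y(0)$,
$$Z\in\Real p',\qquad\nabla Z\in p'\wedge TN,\qquad\text{where }p'=e(0)h_0^{-1}p .$$

The linear isometries $A_t=s(t)e(t)^{-1}$ preserve all $\nabla^kR$, and $\Real A_t^{-1}\zeta\to\Real p'$. By Lemma \ref{LemAl}(a), the line $\Real p'$ is aligned. If it is the normal line of $\Sigma$, then $Z$ is normal to $\Sigma$ by Lemma \ref{LemJac}. If not, Lemma \ref{LemAl}(b) gives a boost in the isotropy algebra that has the normal line as an eigenline. This field is normal to $\Sigma$ by the same lemma. In both cases $\Sigma$ is a Killing horizon.

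For the last statement put $q'=m_0q$. The same computation, applied to the equality $K(m)=K(eh^{-1}b^{-1})$, gives a local Killing field $Z'\neq0$ of $M$ with $Z'\in\Real q'$ and $\nabla Z'\in q'\wedge TM$ at the base point of $m_0$. We now take a limit of graphs, as in \cite{Z1}. The graph of $A_t$ is closed under all multilinear operators $\nabla^kR$ of $N\times M$. These graphs converge to a subspace whose projection to $TM$ is $q'^\perp$. So $q'^\perp$ is closed under all $\nabla^kR$ of $M$. By Cartan's criterion $\exp(q'^\perp)$ is totally geodesic, and by Lemma \ref{LemJac} it is a Killing horizon.
\end{proof}

\begin{cor}
Let $M$ be a closed analytic Lorentzian manifold without Killing horizons, for instance one without local Killing fields. Then:
\begin{itemize}
\item every germ of isometry from a simply connected analytic Lorentzian manifold $N$ to $\tM$ extends to a local isometry $N\to\tM$;
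\item $\tM$ is not a proper open subset of a connected analytic Lorentzian manifold;
\item if an analytic Lorentzian manifold $M'$ is closed or geodesically complete, and a non-empty open subset of $M'$ is isometric to an open subset of $M$, then $\widetilde{M'}$ is isometric to $\tM$.
\end{itemize}
\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{Th2} and the monodromy principle. For the second, note that the identity of $\tM$ could not be continued along a path to a boundary point. For the third, we have a local isometry $\widetilde{M'}\to\tM$. If $M'$ is geodesically complete, this map is a covering. If $M'$ is closed, the inverse germ extends too, by Theorem \ref{Th2} with source $\tM$ and target $M'$.
\end{proof}

\begin{ex}
The Clifton--Pohl torus is the quotient of $\Real^2\setminus\{0\}$, with the metric $2\,dx\,dy/(x^2+y^2)$, by a homothety; see \cite{BM} for its extensions. The local isometry $(x,y)\mapsto(1/x,1/y)$ cannot be continued to the line $x=0$. This line is a horizon of the Killing field $x\partial_x+y\partial_y$. So the obstruction in Theorem \ref{Th2} does occur, and Theorem \ref{Th1} does not extend from Killing fields to arbitrary germs of isometries.
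\end{ex}

\section{Connections with skew torsion}\label{SecTor}

We first extend, for analytic metrics, the completeness theorem for timelike Killing fields \cite{RS} to fields that need not descend to $M$.

\begin{cor}\label{CorTime}
Let $M$ be a closed analytic Lorentzian manifold. If $\tM$ has a Killing field $W$ with $g(W,W)\leq-1$, then $M$ is geodesically complete.
\end{cor}

\begin{proof}
Let $c:[0,1)\to\tM$ be a geodesic, and write $\dot c=\alpha W+v$ with $v\perp W$. Since $g(\dot c,W)$ and $g(\dot c,\dot c)$ are constant, $\alpha$ and $g(v,v)$ are bounded. By Theorem \ref{Th1}, $W$ is complete. Consider the curve $\bar c(t)=\varphi^W_{h(t)}(c(t))$, whose velocity is $(\alpha+\dot h)W+d\varphi^W_h(v)$. The condition $\dot{\bar c}\perp\zeta$ is a differential equation for $h$. For its solution with $h(0)=0$ we have
$$0\leq|\dot{\bar c}|^2=g(\dot{\bar c},\dot{\bar c})\leq g(v,v)-(\alpha+\dot h)^2 .$$
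So $h$ is defined on $[0,1)$, and both $h$ and $\bar c$ converge as $t\to1$. Hence $c$ converges, its velocity is bounded, and it extends.
\end{proof}

A metric connection with skew torsion $T$ has the form $\nabla^T=\nabla+\frac12T$ and has the same geodesics as $\nabla$. Let $R^T$ be its curvature.

\begin{cor}
Let $\nabla^T$ be such a connection on a closed Lorentzian manifold $M$. It is geodesically complete in each of the following cases:
\begin{itemize}
\item $g$ is analytic and the holonomy algebra of $\nabla^T$ annihilates a timelike vector; for parallel torsion this is the case $\dim L=1$ of the list in \cite[Section 9]{EG};
\item $g$ and $T$ are smooth, $\nabla^TT=0$ and $\nabla^TR^T=0$; then $\tM$ is a naturally reductive homogeneous space, so the classification in \cite[Section 10]{EG} applies to it.
\end{itemize}
\end{cor}

\begin{proof}
In the first case $\tM$ has a $\nabla^T$-parallel unit timelike field $W$. It is Killing, since $\nabla W=-\frac12T(\cdot,W)$ is skew-symmetric. So Corollary \ref{CorTime} applies. In the second case $\nabla^T$, and hence $g$, is analytic in normal coordinates \cite[Ch.~VI]{KN}. The transvection algebra acts on $\tM$ by Killing fields, and each geodesic is a trajectory of one of them. These fields are complete by Theorem \ref{Th1}.
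\end{proof}

\end{document}
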